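# Gauge enhancement in the Hall algebra of Kleinian Calabi–Yau 4-folds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the coherent cohomological Hall algebra of the orbifold $[\mathbb C^2/\Gamma]\times\mathbb C^2$ for every non-trivial finite $\Gamma\subset SL_2$. It is the enveloping algebra of an explicit Lie superalgebra, in which invariant positive modes of $E(5|10)$ act on currents of the affine Lie algebra attached to $\Gamma$.

## 1. Introduction

### 1.1. Hall algebras of Calabi–Yau 4-folds

Cohomological Hall algebras categorify Donaldson–Thomas invariants of Calabi–Yau 3-folds [KS]. In dimension four, the $K$-theoretic invariants of Oh–Thomas [OT] are locally Euler characteristics of two-periodic spinor complexes. Cao [C] recently constructed a Hall product on the cohomology of these complexes for points on $\mathbb C^4$. He showed that the resulting algebra is the enveloping algebra of a *BPS Lie superalgebra*. By computing its equivariant Euler characteristic he recovered Nekrasov's formula [N], first proved by Kool–Rennemo [KR].

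An Euler characteristic determines neither the BPS spaces nor their bracket. We find both for the orbifolds $[\mathbb C^2/\Gamma]\times\mathbb C^2$, whose numerical theory in the cyclic case was studied in [CKM].

### 1.2. Kleinian orbifolds

Write $W=\mathbb C^4=U\oplus U'$, with coordinates $x_1,x_2$ on $U$ and $x_3,x_4$ on $U'$. Let $\Gamma\subset SL(U)$ be finite and non-trivial. Let $\mathfrak s$ be the corresponding simple Lie algebra, of rank $r$ and with Cartan subalgebra $\mathfrak h$. Let $\widehat{\mathfrak n}=\mathfrak n_+\oplus z\mathfrak s[z]$ be the positive part of its affinization. The McKay correspondence identifies the affine root lattice with the representation ring of $\Gamma$, and the imaginary root $\delta$ with the regular representation.

Give $W\times\mathbb C^*$ the volume form $\mathrm{vol}=dx_1dx_2dx_3dx_4\,dz/z$. The divergence-free vector fields (even) and closed two-forms (odd) form a Lie superalgebra $\mathfrak e$ of type $E(5|10)$ [Ka]. Vector fields act by Lie derivatives, and $\iota_{[\omega,\omega']}\mathrm{vol}=\omega\wedge\omega'$. Let $\mathfrak e_n$ be the part of weight $n$ in $z$, and $\mathfrak e_+=\bigoplus_{n>0}\mathfrak e_n$.

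**Definition 1.1.** Let $Y=U'\times\mathbb C^*$ be the $\Gamma$-fixed locus. Let $\mathfrak a=\mathcal O(Y)\oplus\Omega^3(Y)$ be the square-zero extension with odd second summand. Then $\mathfrak e^\Gamma$ acts on $\mathfrak a$ by the derivations
$$\rho(\xi)=L_{\xi|_Y},\qquad \rho(\omega)f=\omega|_Y\wedge df,\qquad \rho(\omega)\psi=\frac{\omega\wedge\psi}{\mathrm{vol}}\Big|_Y,$$
where $f\in\mathcal O(Y)$ and $\psi\in\Omega^3(Y)$.

Set $A=\mathbb C[x_3,x_4,dx_3]$, with $dx_3$ odd. We identify $\mathfrak a=A[z^{\pm1}]$ by sending $dx_3$ to $dx_4\wedge\frac{dz}z\wedge dx_3$. In this way $\mathfrak e_+^\Gamma$ acts on $\widehat{\mathfrak n}\otimes A\subset\mathfrak s\otimes\mathfrak a$.

**Theorem 1.2.** *The Hall algebra $\mathsf H$ of $[U/\Gamma]\times U'$, defined in Section 2, is*
$$\mathsf H\cong \mathrm U\big(\mathfrak e_+^\Gamma\ltimes(\widehat{\mathfrak n}\otimes A)\big).$$
*Here $\mathfrak e_n^\Gamma$ has dimension vector $n\delta$, and $\widehat{\mathfrak n}_\alpha\otimes A$ has dimension vector $\alpha$.*

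Along the way we show that the BPS spaces

- vanish outside the affine roots (Proposition 3.3),
- do not depend on stability (Proposition 3.4),
- are given in class $n\delta$ by the Hodge cohomology of the crepant resolution, for every $n$ (Proposition 3.7).

### 1.3. Relation to M-theory

Douglas [Do] argued that the matrix model of $D0$-branes at a Kleinian singularity should produce the enhanced gauge symmetry $\mathfrak s$. Twists of matrix theory are studied in [HP], and $E(5|10)$ governs twisted eleven-dimensional supergravity [RSW]. Theorem 1.2 can be read as a twisted form of Douglas' prediction for any number of branes, including the coupling of the gauge fields to gravity. No physics enters the proof.

### 1.4. Earlier work

For the usual topological Hall algebras of preprojective algebras, Kac–Moody algebras were found inside the BPS Lie algebra in [Da, DHS]. The tripled cyclic quiver was treated in [J]. The purity arguments of that theory do not apply directly to coherent cohomology.

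We replace them by a weight bound. It is a cohomological version of Okounkov's rigidity argument [O], proved with the stratification method of Teleman and Halpern-Leistner [T, HL]. It applies because the spinor complex, although written using a preferred axis, does not depend on that axis. Section 2 adapts the constructions of [C], and Proposition 3.4 is the coherent analogue of the wall-crossing isomorphism of [DM].

## 2. The Hall algebra

We allow $\Gamma=1$ until the end of Section 3.2.

### 2.1. The spinor complex

Orient the McKay graph to get a quiver $Q$ with vertex set $I$, acyclic if $\Gamma\ne1$. Let $V$ be a $\Gamma$-module with multiplicity spaces $V_i$ and dimension vector $\alpha$. Put $G=GL(V)^\Gamma$, $\mathfrak g=\operatorname{Lie}G$, $\operatorname{tr}=|\Gamma|^{-1}\operatorname{Tr}_V$, and
$$M=(\operatorname{End}V\otimes U)^\Gamma,\quad R=(\operatorname{End}V\otimes W)^\Gamma=M\times\mathfrak g\times\mathfrak g,\quad E=(\operatorname{End}V\otimes\Lambda^2W)^\Gamma .$$
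We write points of $R$ as $(B,X_3,X_4)$, with $B=(X_1,X_2)$. The space $M$ is $T^*\operatorname{Rep}(Q,\alpha)$, with moment map $\mu=[X_1,X_2]$.

The Tits form $q(\alpha)=\dim\mathfrak g-\frac12\dim M$ is non-negative, with radical $\mathbb Z\delta$. The positive roots are the non-zero dimension vectors with $q\le1$.

Let $v_1,\dots,v_4$ be the standard basis of $W$. The section $s=\sum_{i<j}[X_i,X_j]\,v_i\wedge v_j$ of $E$ is isotropic for the form given by $\operatorname{tr}$ and the wedge product. If $Z$ is its zero scheme, $[Z/G]$ is the stack of finite length sheaves of class $\alpha$ on the orbifold.

Let $F=(\operatorname{End}V\otimes v_4\wedge W)^\Gamma$, a maximal isotropic subspace of $E$, and let $\mathbb S=\Lambda^\bullet F^\vee$ be the spinor module. Since $G$ acts trivially on $\det F$, its action on $\mathbb S$ is the spin action. Let $K=\mathcal O_R\otimes\mathbb S$, with differential Clifford multiplication by $s$. Its cohomology sheaves are $\mathcal O_Z$-modules. Set
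$$\mathsf H_\alpha=H^\bullet\big(\Gamma(R,K)^G\big),\qquad \mathsf H=\bigoplus_\alpha\mathsf H_\alpha .$$

We use two descriptions of $K$.

(a) The group $SL(U')$ preserves $s$ and acts on $\mathbb S$ through the spin group, so it acts on $K$. If $\Gamma=1$, so does $SL(W)$.

(b) Let $R'=M\times\mathfrak g\cong F$ and $w=\operatorname{tr}(X_3\mu)$. Then $K=\Omega^\bullet_{R'}\otimes\mathcal O_{\mathfrak g}$, with differential $\iota_{X_4}+dw\wedge$ up to signs. This is the Cartan model for the Hodge cohomology of $[R'/G]$ (see [To]), twisted by $dw$. Its cohomology therefore depends only on this stack and on $w$, and the de Rham differential $d$ acts on it.

In (b), give one-forms degree $1$ and the entries of $X_4$ degree $2$, and subtract $\dim M$. We call the result the *degree*. The torus $\tau$ scaling $(B,X_3)$ with weights $(1,-2)$ also acts.

For $\alpha\neq0$, the differential does not involve the scalar parts of $X_3,X_4,dX_3$. Hence
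$$\mathsf H_\alpha=A\otimes\mathsf H^{\rm red}_\alpha. \tag{2.1}$$

### 2.2. The Hall product

Superscripts such as $\ge0$, $0$, $<0$ refer to weights of a cocharacter $\lambda$. For $V=V'\oplus V''$ of dimension $\alpha'+\alpha''$, let $\lambda$ scale $V'$, and let $P$ be the stabilizer of $V'$. Consider
$$[R^0/G^0]\xleftarrow{\ \pi\ }[R^{\ge0}/P]\xrightarrow{\ p\ }[R/G].$$
The map $p$ is proper, and $p^!\mathcal O=\det F^{<0}[-\dim F^{<0}]$. Wedging with $\det(F^{<0})^\vee$ gives a chain map $\pi^*(K'\boxtimes K'')\to p^!K$, and the trace map of $p$ defines an associative product. This is [C, Prop. 3.2, Thm. 3.5], whose proofs are unchanged on taking $\Gamma$-invariants.

In description (b), the product is pull-back of forms followed by the Gysin map. It preserves degrees and $\tau$-weights. We multiply it by $(-1)^{\langle\alpha',\alpha''\rangle}$, where $\langle\ ,\ \rangle$ is the Euler form of $Q$.

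**Lemma 2.1.** *The following operators are derivations of $\mathsf H$:*

1. *$D_f=\operatorname{tr}f(X_1,X_2)$ for $f\in\mathcal O(U)^\Gamma$, and more generally traces of words in the $X_j$;*
2. *$D_{h,a}=\sum_ih_i\operatorname{Tr}_{V_i}a$ for $h\in\mathbb C^I$ and $a\in\{X_3,X_4,dX_3\}$;*
3. *$d$, and the operators $\partial_3,\partial_4,\iota_3=\partial/\partial(dx_3)$ on the factor $A$;*
4. *the elements of $\mathfrak{sl}(U')$.*

*Proof.* Traces are additive on block triangular matrices. Pull-back and Gysin maps commute with $d$, with translations and with contraction by a translation. This gives (1)–(3).

The chain map above identifies $\mathbb S'\otimes\mathbb S''$, up to a line, with the subspace of $\mathbb S$ killed by $E^{>0}$. This identification is linear over the Clifford algebra of $E^0$, hence unique up to a scalar. As $SL(U')$ has no characters, (4) follows. ∎

Let $\xi_f$ be the Hamiltonian vector field of $\operatorname{tr}f$ on $M$. Up to sign, Clifford multiplication by $v_3\wedge\xi_f$ is $[d,D_f]$, and Clifford multiplication by $v_4\wedge\xi_f$ is contraction with $\xi_f$. So $[d,D_f]$ and the derivation
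$$\iota_f:=[x_3\partial_4,[d,D_f]]$$
transform as a doublet of $SL(U')$. Moreover, $\iota_f$ has degree $-1$, is linear over functions, and satisfies
$$[\iota_f,[d,D_g]]=c\,D_{\{f,g\}} \tag{2.2}$$
for a constant $c\ne0$ independent of $\alpha$.

### 2.3. Factorization

The joint spectrum of $(X_3,X_4)$ makes $\mathsf H_\alpha$ a quasi-coherent sheaf on $\Sigma_\alpha=\prod_i\operatorname{Sym}^{\alpha_i}U'$. The product is $\mathcal O(\Sigma_\alpha)$-linear by Lemma 2.1.

**Lemma 2.2.** *Let $\xi',\xi''$ be cycles with disjoint supports. The product identifies the étale stalk of $\mathsf H_{\alpha'}\boxtimes\mathsf H_{\alpha''}$ at $(\xi',\xi'')$ with that of $\mathsf H_{\alpha'+\alpha''}$ at $\xi'+\xi''$. The two orders of multiplication give the same map, with the Koszul sign rule.*

*Proof.* Using $SL(U')$, assume that the $x_4$-coordinates of the two supports are disjoint. After étale base change, $X_4$ is block diagonal with disjoint spectra, and the group is $G^0$.

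Now $\operatorname{ad}X_4$ is invertible off the diagonal blocks. So restriction of forms to $R'^{\,0}$ is a quasi-isomorphism for $\iota_{X_4}$. It remains one after adding $dw\wedge$, because the Koszul homotopy and $dw\wedge$ both raise the form degree, so the perturbation series terminates.

The product becomes $i_*\pi^*$ divided by $\det(\operatorname{ad}X_4|\mathfrak g^{<0})$, where $i\colon R'^{\,\ge0}\to R'$ is the inclusion. Scale the coordinates of $R'^{\,<0}$ in $w$ by a parameter $t$. The endomorphism $i^*i_*$ depends polynomially on $t$ and is constant for $t\ne0$. At $t=0$ it is the Euler class $\det(\operatorname{ad}X_4|R'^{\,<0})$, by the Künneth formula.

Thus the product followed by restriction is multiplication by the unit
$$(-1)^{\langle\alpha',\alpha''\rangle}\det(\operatorname{ad}X_4|M^{<0}).$$
This unit is symmetric, since $M^{<0}$ and $M^{>0}$ are dual and have dimension $\langle\alpha',\alpha''\rangle+\langle\alpha'',\alpha'\rangle$ modulo $2$. ∎

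Call a section *torsion* if it is supported on the small diagonal $\Delta\cong U'$ of $\Sigma_\alpha$. For $\alpha\ne0$, the *BPS space* $\mathfrak b_\alpha\subset\mathsf H_\alpha$ consists of the torsion sections. By (2.1), $\mathfrak b_\alpha=A\otimes N_\alpha$ for an $SL(U')$-module $N_\alpha$.

**Proposition 2.3.** *The space $\mathfrak b=\bigoplus\mathfrak b_\alpha$ is a Lie subalgebra, and the symmetrized product $\operatorname{Sym}\mathfrak b\to\mathsf H$ is an isomorphism. In particular $\mathsf H=\mathrm U(\mathfrak b)$. For $k\ge2$, the functors $H^0_\Delta$ and $H^1_\Delta$ vanish on $\operatorname{Sym}^k\mathfrak b$.*

*Proof.* Let $P_k\subset\mathsf H$ consist of the sections supported on cycles with at most $k$ distinct points. By Lemma 2.2, the map $\operatorname{Sym}^k\mathfrak b\to P_k/P_{k-1}$ is an isomorphism over the locus of cycles with exactly $k$ points.

The target injects into its sections over that locus. The source equals its sections there, by Hartogs' theorem. Indeed, each $\mathfrak b_\alpha$ is a union of iterated extensions of $\mathcal O_{U'}$, and the diagonals of $U'^k$ have codimension two. This proves the isomorphism, and the same depth estimate gives the last claim.

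A commutator of two elements of $\mathfrak b$ lies in $P_2$. It vanishes on two-point cycles by Lemma 2.2, so it lies in $P_1=\mathfrak b$. ∎

## 3. The BPS spaces

### 3.1. The weight bound

Let $\sigma$ be a cocharacter of $SL(U')$, or of $SL(W)$ if $\Gamma=1$. Let $R^{\rm un}$ be the set of points whose image in $R/\!/G$ has a limit under $\sigma(t)$ as $t\to0$.

This is the unstable locus of $G\times\mathbb C^*$ for a character of the second factor. It therefore has a Kempf–Ness stratification [H]. Each stratum has the form
$$\Theta_\lambda=G\times^P\pi^{-1}(R^{0,ss}),$$
where $\lambda=(\lambda_0,\sigma)$ for a rational cocharacter $\lambda_0$ of $G$, and $R^{0,ss}\subset R^0$ is open. Harder–Narasimhan strata have the same form, with $\lambda$ in $G$.

Write $\|\cdot\|$ for the sum of the absolute values of the $\lambda$-weights, and put
$$\eta(\lambda)=\tfrac12\|R\|-\tfrac12\|\mathfrak g\|-\tfrac14\|E\|.$$

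**Lemma 3.1.** *The $G$-equivariant cohomology of $K$ with supports in $\Theta_\lambda$ has $\lambda$-weights at most $-\eta(\lambda)$. Up to shift, its part of weight $-\eta(\lambda)$ is the cohomology on $[R^{0,ss}/G^0]$ of the spinor complex of $(E^0,s)$ twisted by*
$$\mathcal L=\det R^{<0}\otimes(\det\mathfrak g^{<0})^{-1}\otimes(\det E^{>0})^{1/2}.$$

*Proof.* Let $\nu=R^{<0}/\mathfrak g^{<0}$ be the normal bundle of the stratum. Filtering by pole order gives the pieces $K\otimes\operatorname{Sym}^k\nu\otimes\det\nu$. Pushing forward to $[R^{0,ss}/G^0]$ introduces functions on $R^{>0}$ and Lie algebra cochains of $\mathfrak g^{>0}$.

The spaces $\nu$, $(R^{>0})^\vee$ and $(\mathfrak g^{>0})^\vee$ have strictly negative weights. The top weight space of $\mathbb S$ is the spinor module of $E^0$ twisted by $(\det E^{>0})^{1/2}$, and $E^{>0}$ kills it. Finally, the weights of $R$, $\mathfrak g$ and $E$ each sum to zero, so $\mathcal L$ has weight $-\eta(\lambda)$. ∎

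To evaluate $\eta$, let $V=\bigoplus_cV_c$ be the grading by $\lambda_0$, and set $V(t)=\bigoplus_{t\le c<t+1}V_c$. Put
$$\Lambda(c)=\tfrac12|c+1|+\tfrac12|c-1|-|c|.$$
Then $\Lambda(c-c')$ is the length of the set of $t$ for which $c,c'\in[t,t+1)$.

### 3.2. The BPS spaces: smooth points

**Proposition 3.2.** *If $\Gamma=1$, then $\mathfrak b_n=\mathsf H_1\otimes C_n$ with $\dim C_n=1$. Here $\mathsf H_1=\Omega^\bullet(U)\otimes A$ is the contribution of the scalar matrices.*

*Proof.* By [C, Thm. 1.3], $\mathsf H$ is isomorphic, as a sheaf on $\coprod\operatorname{Sym}^nW$, to the symmetric algebra on its sections supported on the small diagonals. Splitting off scalar matrices writes these sections as $\mathsf H_1\otimes C_n$, for a finite-dimensional $SL(W)$-module $C_n$. Products of two or more factors have no torsion, so $\mathfrak b_n=\mathsf H_1\otimes C_n$. We use induction on $n\ge2$, with $\sigma=(1,1,-1,-1)$.

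*Step 1: the bound.* The weights of $\Lambda^2W$ are $2,-2,0,0,0,0$. A weight $c$ of $\operatorname{End}V$ therefore contributes $\Lambda(c)-\frac12\Lambda(c-1)-\frac12\Lambda(c+1)$ to $\eta$. With $m(t)=\dim V(t)$ this gives
$$\eta(\lambda)=\int_0^1\frac12\sum_{j\in\mathbb Z}\big(m(t+j)-m(t+j+1)\big)^2dt\ \ge\ 1.$$
Equality requires $j\mapsto m(t+j)$ to be the indicator function of an interval for almost all $t$. Equivalently, the weights of $V$ are simple and consecutive ones differ by $1$. An optimal $\lambda_0$ is traceless, so only one $\lambda$ qualifies.

*Step 2: the extremal stratum.* For this $\lambda$, number the weight lines $V_1,\dots,V_n$ in increasing order. The group $G^0$ is a torus, and $R^0$ consists of the data
$$a_j\in\operatorname{Hom}(V_{j+1},V_j)\otimes U,\qquad b_j\in\operatorname{Hom}(V_j,V_{j+1})\otimes U'.$$
By the Kirwan–Ness criterion, $R^{0,ss}$ is the semistable locus for a non-zero multiple of the character $(j-\frac{n+1}2)_j$. So it is either $\{\text{all }a_j\ne0\}$ or $\{\text{all }b_j\ne0\}$. It is the second, because points with $b=0$ have optimal cocharacter $\sigma$. The quotient is a product of $n-1$ resolved conifolds.

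The scalar part of $E^0$ contributes a tensor factor of dimension $4$. The rest of $E^0$ has rank $6n-8$, and $s$ gives the equations
$$a_j\otimes b_j=0,\qquad a_j\wedge a_{j+1}=0,\qquad b_j\wedge b_{j+1}=0.$$
They cut out the reduced diagonal $\mathbb P^1$. It has codimension $3n-4$, half the rank, and its normal bundle has degree $-2$.

Locally we can write $s=(u,u')$ with $u$ a system of normal coordinates. Isotropy makes $u'$ a skew matrix times $u$, so the spinor complex is a Koszul complex. Its only cohomology sheaf is a square root of the determinant of the normal bundle, of degree $-1$.

On $\mathbb P^1$ the line $\operatorname{Hom}(V_j,V_{j+k})$ has degree $k$. Put $s_k=k(n-k)$ and $T=\sum_{k=1}^ns_k$. Then
$$\deg R^{<0}=-4T+2s_1,\qquad\deg\mathfrak g^{<0}=-T,\qquad\deg E^{>0}=6T-2s_1-s_2 .$$
Hence $\deg\mathcal L=s_1-s_2/2=1$, and the twisted cohomology sheaf is $\mathcal O_{\mathbb P^1}$. By Lemma 3.1, the cohomology with supports in $R^{\rm un}$ has weights at most $-1$, and weight $-1$ has multiplicity $4$.

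*Step 3: comparison.* The same cohomology is the abutment of a spectral sequence starting from the local cohomology of $\mathsf H_n$ along $\operatorname{Sym}^nU$. For $\mathsf H_1$ this lies in degree $2$ and has top weight $-1$, of multiplicity $4$.

By induction, products of two or more factors contribute only weights at most $-2$. So in weights at least $-1$ only $\mathsf H_1\otimes C_n$ contributes, and there are no differentials. Therefore $C_n$ has no positive weights, and its weight zero part is a line. The weights of an $SL(W)$-module sum to zero, so $C_n$ is this line. ∎

### 3.3. The BPS spaces: roots

From now on $\Gamma\ne1$.

**Proposition 3.3.** *If $q(\alpha)\ge2$, then $\mathfrak b_\alpha=0$.*

*Proof.* Take $\sigma=(0,0,1,-1)$. A weight $c$ of $\mathfrak g$ contributes $\Lambda(c)$ to $\eta$, and a weight $c$ of $M$ contributes $-\frac12\Lambda(c)$. The function $\bar q=\min(q,2)$ is subadditive, since $q$ vanishes only on its radical. Thus
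$$\eta(\lambda)=\int_0^1\sum_{j\in\mathbb Z}q\big(V(t+j)\big)\,dt\ \ge\ \bar q(\alpha).$$

The intersection $Z\cap R^{\rm un}$ is the locus where $X_4$ is nilpotent. The local cohomology of $A$ along $x_4=0$ lies in degree $1$ and has top weight $-1$.

We claim that the local cohomology of $\mathfrak b_\alpha$ has weights at most $-\bar q(\alpha)$. By induction and subadditivity, this holds for the other summands of $\mathsf H_\alpha$ in Proposition 2.3. A larger weight would survive the spectral sequence, contradicting Lemma 3.1.

If $q(\alpha)\ge2$, the $SL(U')$-module $N_\alpha$ thus has only negative weights, so it is zero. ∎

Fix a generic real slope function, so that dimension vectors of equal slope are proportional. Let $\mathsf H^{ss}_\alpha$ be the cohomology of $K$ on the semistable stack. On $Z$, semistability is that of $B$ alone, because $X_3$ and $X_4$ preserve its Harder–Narasimhan filtration. Let $\mathfrak b(\zeta)$ be the part of $\mathfrak b$ of slope $\zeta$.

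**Proposition 3.4.** *If $\alpha$ has slope $\zeta$, restriction gives an isomorphism $\mathrm U(\mathfrak b(\zeta))_\alpha\to\mathsf H^{ss}_\alpha$. In particular, $\mathfrak b_\alpha$ is the torsion part of $\mathsf H_\alpha^{ss}$.*

*Proof.* For $\lambda$ in $G$ we have $\eta(\lambda)=0$, since $R\cong F\oplus\mathfrak g$ and $E\cong F\oplus F^\vee$. So only the top weight part in Lemma 3.1 occurs. It is the image of the chain map defining the product. Hence the product identifies $\bigotimes_j\mathsf H^{ss}_{\beta_j}$ with the cohomology supported on the stratum of type $(\beta_1,\dots,\beta_k)$.

Let $\Pi_{\beta_\bullet}=\bigotimes_j\mathrm U(\mathfrak b(\zeta_j))_{\beta_j}$, where $\zeta_j$ is the slope of $\beta_j$. The product maps it to the cohomology supported on the closure of the stratum. For $k\ge2$, induction shows that it maps isomorphically onto the cohomology supported on the stratum itself. Adding the strata one at a time, we find that $\bigoplus_{k\ge2}\Pi_{\beta_\bullet}$ is the cohomology supported on the unstable locus.

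By the PBW theorem, this space injects into $\mathsf H_\alpha$ with complement $\mathrm U(\mathfrak b(\zeta))_\alpha$. The long exact sequence for supports gives the result. ∎

We recall some standard facts on stable modules over the preprojective algebra.

- In the dimension of a real root there is at most one, and it is rigid.
- In dimension $\delta$ they form the minimal resolution $S$ of $U/\Gamma$ [CS].
- In dimension $n\delta$ with $n\ge2$ there are none [BS].

Also $H^0(S,\Omega^\bullet)=\Omega^\bullet(U)^\Gamma$. The only higher Hodge group is $H^1(S,\Omega^1)\cong H^1(S,T_S)$, of dimension $r$ [BW].

**Proposition 3.5.** *For a real root $\alpha$ we have $\dim N_\alpha\le1$. Moreover $N_\delta=H^\bullet(S,\Omega^\bullet)$. The class $1\in N_\delta$ has degree $-2$, and $D_{h,X_4}1\ne0$ for some $h$ with $h\cdot\delta=0$.*

*Proof.* These dimension vectors are primitive, so $\mathfrak b=\mathsf H^{ss}$ in them. On the stable locus, $\mu$ is a submersion to $(\mathfrak g/\mathbb C)^\vee$. So $w$ is Morse–Bott with hyperbolic normal bundle. Pull-back to $\mu^{-1}(0)\times\mathfrak g$, followed by the Gysin map, identifies $N$ with the Hodge cohomology of the moduli space.

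The class $1$ has degree $2(\dim\mathfrak g-1)-\dim M=2q-2$. The operator $D_{h,X_4}$ is multiplication by the corresponding tautological first Chern class. This class is non-zero on $S$ for the GIT polarization, which has positive degree on the exceptional curves. ∎

### 3.4. The BPS spaces: multiples of $\delta$

For $\alpha=n\delta$, let $\mathcal M_n=M^{ss}/\!/G$. Let $\mathcal H_n$ be the cohomology sheaf of the invariant direct image of $K$ on $\mathcal M_n$, and let $A\otimes\mathcal N_n$ be its torsion subsheaf.

The direct sum maps $\mathcal M_a\times\mathcal M_b\to\mathcal M_{a+b}$ are finite, and the maps in Section 2.3 are local over them. So Proposition 2.3 holds for these sheaves:
$$\bigoplus_n\mathcal H_n\cong\operatorname{Sym}\Big(\bigoplus_{n>0}A\otimes\mathcal N_n\Big). \tag{3.1}$$

**Lemma 3.6.** *Embed $S$ diagonally in $\mathcal M_n$. Up to a shift of degree, there is an isomorphism $\mathcal N_n\cong\Omega_S^\bullet$ compatible with functions and with $d$. If $h\cdot\delta=0$, the operators $D_{h,a}$ vanish on $\mathcal N_n$.*

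*Proof.* Let $B=\bigoplus_jp_j^{\oplus n_j}$, with distinct $p_j\in S$. Its stabilizer is $G_B=\prod GL_{n_j}$, and its symplectic slice is $M_B=\bigoplus\mathfrak{gl}_{n_j}\otimes T_{p_j}S$. By the symplectic slice theorem [L], near the orbit of $B$ the Hamiltonian space $M$ is formally isomorphic to
$$G\times^{G_B}\big((\mathfrak g/\mathfrak g_B)^\vee\oplus M_B\big).$$
In this model $w$ is the potential of $M_B$ plus the non-degenerate pairing of $\mathfrak g/\mathfrak g_B$ with its dual.

By description (b) and the Künneth formula, $\mathcal H_n$ agrees formally at $B$ with the tensor product of the spaces $\mathsf H_{n_j}$ for $\Gamma=1$. This has no torsion if there are two or more factors. For one factor, Proposition 3.2 applies.

It follows that the coherent sheaf $\mathcal N_n$ is killed by the ideal of $S$. If a function $f$ kills it, so does $df=[d,f]$. Hence $\mathcal N_n$ is an $\Omega^\bullet_S$-module, locally free of rank one.

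Its lowest degree part is a line bundle on $S$, on which $d$ is a connection. This bundle has degree zero on each exceptional curve, so it is trivial. The connection form is $\tau$-invariant, and $S$ has no non-zero invariant one-forms. This proves the first claim.

If $h\cdot\delta=0$, the linear function $\sum h_i\operatorname{Tr}_{V_i}$ vanishes on $\mathfrak g_B$. So in the model $D_{h,X_4}$ is zero and $D_{h,X_3}$ lies in the Jacobian ideal. Finally, $D_{h,dX_3}=[d,D_{h,X_3}]$. ∎

**Proposition 3.7.** *For every $n\ge1$ there is an exact sequence*
$$0\to H^1(S,\Omega^1)\otimes A\to\mathfrak b_{n\delta}\to\Omega^\bullet(U)^\Gamma\otimes A\to0 .$$

*Proof.* Consider the multiplicative spectral sequences $H^p(\mathcal M_n,\mathcal H_n)\Rightarrow\mathsf H^{ss}_{n\delta}$. By (3.1), the second page has two summands: the torsion module $A\otimes H^\bullet(\mathcal N_n)$, and a module of products on which $H^0_\Delta$ and $H^1_\Delta$ vanish.

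We show degeneration by induction on $n$. The products are permanent cycles by multiplicativity. A differential on the torsion summand lands in torsion with $p\ge2$, which is zero.

Since $H^1_\Delta$ vanishes on the graded pieces, taking torsion commutes with passing to the associated graded. Now apply Proposition 3.4 and Lemma 3.6. ∎

## 4. The bracket

### 4.1. The bracket: currents

Let $\mathfrak k\subset\mathfrak b$ be the sum of the real root spaces and the subspaces $H^1(S,\Omega^1)\otimes A$.

**Proposition 4.1.** *The space $\mathfrak k$ is an ideal, isomorphic to $\widehat{\mathfrak n}\otimes A$.*

*Proof.* In the dimension of the $i$-th simple root we have $\mathsf H=A$. Let $e_i$ be the class $1$ there. By Proposition 3.3 the $e_i$ satisfy the Serre relations, so they define a homomorphism $\varphi\colon\widehat{\mathfrak n}\to\mathfrak b$. Its image has degree and $\tau$-weight zero. It is killed by $\partial_3,\partial_4,\iota_3$, so it lies in $\bigoplus N_\alpha$.

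*Step 1: $\varphi$ is injective.* As $\mathfrak s$ is simple, a non-zero graded ideal of $\widehat{\mathfrak n}$ contains $z^m\mathfrak s[z]$ for some $m$. So suppose that the image is finite-dimensional.

Choose an indecomposable preprojective representation $B_0$ of $Q$ whose dimension vector $\alpha$ is not a weight of the image. Its orbit $O\subset\operatorname{Rep}(Q,\alpha)$ is open, and $B_0$ is stable for some slope function [Sc, Ki]. Write $B=(B_Q,B^*)\in T^*\operatorname{Rep}(Q,\alpha)$.

For a module concentrated at the vertex $i$, the class of the constant form $1$ is a multiple of a power of $e_i$. This follows from Propositions 2.3 and 3.3 by comparing degrees and $\tau$-weights. Multiply these classes for the spaces $V_i$, with sinks first. The product $u$ lies in $\mathrm U(\operatorname{im}\varphi)$, and up to sign it is the Gysin class of $\{B^*=0\}$.

By PBW, $u$ is a sum of products of at least two factors in order of decreasing slope. These vanish over $B_Q\in O$, since $B_0$ is stable.

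On the other hand, over $O$ the equation $\mu=0$ forces $B^*=0$. So the cohomology of $K$ there equals its cohomology with supports in $\{B^*=0\}$. Restrict forms to the fibre $\{B_Q=B_0,\ X_3=X_4=0\}$, where the differential vanishes. Then $u$ becomes the fundamental class of the origin in local cohomology, which is non-zero. This is a contradiction.

*Step 2: $\mathfrak k=A\otimes\operatorname{im}\varphi$.* The image of $\varphi$ is supported where $B$ is nilpotent. It therefore maps to zero in $H^0(S,\Omega^\bullet)$. The claim follows by counting dimensions, using Propositions 3.5 and 3.7.

Brackets of real root spaces lie in $\mathfrak k$ by the same support argument. Restriction from $\bigoplus\mathfrak b_{n\delta}$ to sections of $A\otimes\mathcal N_n$ preserves brackets. So $\mathfrak k$ is an ideal.

*Step 3: the bracket is $A$-bilinear.* Write $a$ also for the generator of $A$ corresponding to $X_3$, $X_4$ or $dX_3$. The operator $D_{h,a}-(h\cdot\alpha)a$ preserves $\varphi(\widehat{\mathfrak n}_\alpha)$ and changes its degree or $\tau$-weight. Hence
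$$D_{h,a}=(h\cdot\alpha)\,a\quad\text{on }\mathfrak k_\alpha. \tag{4.1}$$
Similarly, $D_f$ vanishes on $\mathfrak k$ if $f(0)=0$.

If $\alpha,\beta$ are not proportional, choose $h$ with $h\cdot\alpha=1$ and $h\cdot\beta=0$. The Leibniz rule gives $a[x,y]=[ax,y]$ on $\mathfrak k_\alpha\times\mathfrak k_\beta$, and likewise in the second variable. A real root space commutes with itself by Proposition 3.3. The case of two imaginary roots follows from the Jacobi identity. ∎

### 4.2. The bracket: action on currents

Identify $\mathfrak h$ with $\{h\in\mathbb C^I:h\cdot\delta=0\}$.

**Lemma 4.2.** *Let $y\in\mathfrak b_{n\delta}$. There are a unique derivation $\rho'(y)$ of $\mathfrak a$, of weight $n$ in $z$, and a unique $t\in z^n\mathfrak h\otimes A$ such that $\operatorname{ad}y=\rho'(y)+\operatorname{ad}t$ on $\mathfrak k$. If $\rho'(y)=0$, then $D_{h,a}y=0$ for all $h\in\mathfrak h$.*

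*Proof.* For $h\in\mathfrak h$, Lemma 3.6 gives $D_{h,a}y\in z^n\mathfrak h\otimes A$. Evaluate the identity $[D_{h,a},\operatorname{ad}y]=\operatorname{ad}(D_{h,a}y)$ on a real root space $\mathfrak k_\alpha$. By (4.1),
$$\alpha(h)\,[a,\operatorname{ad}y]=\alpha(D_{h,a}y).$$
So $h\mapsto D_{h,a}y$ preserves every root hyperplane. The root system is irreducible, hence $D_{h,a}y=h\otimes c_a$ for some $c_a\in z^nA$.

On each real root space, $\operatorname{ad}y$ is therefore a first order operator, with symbol given by the $c_a$. Its order zero terms on the $r+1$ simple root spaces are matched uniquely by an $A$-multiple of $z^{n+1}\partial_z$ and an element $t$. These root spaces generate $\mathfrak k$. ∎

The elements with $t=0$ form a subalgebra $\mathfrak m$. Thus
$$\mathfrak b=\mathfrak m\ltimes_{\rho'}\mathfrak k,\qquad\mathfrak m_n\cong\mathfrak b_{n\delta}/\mathfrak k_{n\delta}\cong\Omega^\bullet(U)^\Gamma\otimes A .$$

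We let the derivations of Lemma 2.1 act on $\mathfrak m$ through this quotient. For $j=3,4$, write $D_{x_j}=D_{h,X_j}$ with $h\cdot\delta=1$. Then $D_f$ acts on $\mathfrak m_n$ as $nf$, for $f\in\mathcal O(U)^\Gamma$ and for $f=x_3,x_4$. By (4.1),
$$\rho'(D_fy)=[f|_Y\,z\partial_z,\rho'(y)]. \tag{4.2}$$
The map $\rho'$ also intertwines $d,\partial_3,\partial_4,\iota_3$ and $\mathfrak{sl}(U')$ with their natural actions on $\mathfrak a$, because these operators kill the $e_i$.

**Lemma 4.3.** *The constant form $1_n\in\mathfrak m_n$ has degree $-2$, and can be normalized so that $\rho'(1_n)=z^n\partial_4$.*

*Proof.* Derivations of $\mathfrak a$ have degree at least $-2$. Those of degree $-2$ and weight $n$ that commute with $\partial_3$ are the multiples of $z^n\partial_4$. So the case $n=1$ follows from Proposition 3.5 and Lemma 4.2.

Put $y_n=\operatorname{ad}(D_{x_4}1_1)^{n-1}1_1$, which has degree $-2$. We have
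$$\big[[x_4z\partial_z,z^a\partial_4],z^b\partial_4\big]=-(a+b)z^{a+b}\partial_4, \tag{4.3}$$
so $\rho'(y_n)\ne0$ by (4.2).

The derivations $\iota_f$ and $\iota_3$ kill $y_n$. By (2.2) they act as contractions, so $y_n$ is a function times $1_n$. Thus $\deg1_n\le-2$, and $\rho'(1_n)\ne0$ by (4.2). The claim follows. ∎

### 4.3. The bracket: vector fields and two-forms

The same operators act on $\mathfrak e_n$. Set
$$D_f=\operatorname{ad}(fz\partial_z),\qquad d=\operatorname{ad}(dx_4\wedge dz/z),$$
and let translations and $\mathfrak{sl}(U')$ act naturally. The operators $D_f/n$ make $\mathfrak e_n$ a free $\mathcal O(W)$-module of rank $4|4$, with a translation invariant basis.

The constant two-forms on $W$ generate a Clifford algebra. For $i\le3$ we have $[d,D_{x_i}]=\operatorname{ad}(dx_i\wedge dx_4)$. The other three generators act as contractions and kill $z^n\partial_4$, as does $d$. Hence there is a $\Gamma$-equivariant isomorphism
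$$\mathfrak e_n\cong\Omega^\bullet(U)\otimes A,\qquad z^n\partial_4\mapsto1,$$
under which $D_f=nf$ and $d$ is the de Rham differential in $x_1,x_2,x_3$. This identifies $\mathfrak m_n$ with $\mathfrak e_n^\Gamma$.

Rescaling $\mathrm{vol}$ does not change the isomorphism class of the algebra in Theorem 1.2. We rescale it so that (2.2) holds in $\mathfrak e$ with the same constant. Then the operators $\iota_f$ agree on the two sides.

The two actions of $\mathfrak{sl}(U')$ now have the same commutators with functions, Clifford generators, $\partial_3$ and $\partial_4$. They differ by a homomorphism from $\mathfrak{sl}_2$ to an abelian algebra of functions, so they agree too.

**Proposition 4.4.** *The identification $\mathfrak m=\mathfrak e_+^\Gamma$ preserves brackets.*

*Proof.* The bracket $\mathfrak m_a\times\mathfrak m_b\to\mathfrak m_{a+b}$ comes from a map of sheaves on $\mathcal M_{a+b}\times\Sigma_{(a+b)\delta}$ whose target is killed by the ideal of the diagonal. It is therefore a bidifferential operator. Pull it back to $(U\setminus0)\times U'$.

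The Leibniz rules for $D_f$, $[d,D_f]$, $\iota_f$ and $[d,\iota_f]$ involve only a finite jet of $f$. Invariant polynomials realize every jet at a point of $U\setminus0$. So these rules hold for all linear and quadratic $f$.

Use the coordinates $x=(ax'+bx'')/(a+b)$ and $y=x'-x''$ on two copies of $W$. The bracket commutes with multiplication by the $x_i$ and $dx_i$, and with the corresponding derivatives. It is thus given by a linear functional on
$$\mathbb C[y_1,\dots,y_4]\otimes\Lambda[dy_1,dy_2,dy_3].$$
This functional is even by Lemma 4.3. It is invariant under $SL(U)\times SL(U')$ and vanishes on exact forms.

The even part of the exterior algebra is $U\oplus U'$. Each of these modules occurs exactly once in $\mathbb C[y]$, so the invariant even functionals form a plane. The one belonging to $U$ does not vanish on
$$d(y_1y_3\,dy_2)=y_3\,dy_1dy_2-y_1\,dy_2dy_3 .$$
So the functional is unique up to a scalar. The bracket of $\mathfrak e$ has all the same properties. The scalar relating the two brackets is $1$, by (4.2), (4.3) and Lemma 4.3. ∎

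*Proof of Theorem 1.2.* By Propositions 2.3, 4.1 and 4.4, it remains to show that $\varepsilon=\rho'-\rho$ vanishes.

The map $\varepsilon$ intertwines the operators $D_f,d,\partial_3,\partial_4,\iota_3$ and $\mathfrak{sl}(U')$, and it kills $1_n$. It therefore kills $\mathcal O(U)^\Gamma\otimes A$. Since $\mathfrak{sl}(U')$ carries $1_n$ to a non-zero multiple of $dx_1dx_2$, it also kills $\Omega^2(U)^\Gamma\otimes A$.

Let $\phi\in\Omega^1(U)^\Gamma$. Then $\varepsilon(\phi)$ is an odd derivation commuting with $\partial_3,\partial_4,\iota_3$. So $\varepsilon(\phi)=\kappa z^n\iota_3$ for a scalar $\kappa$. But
$$\kappa z^n\partial_3=[d,\varepsilon(\phi)]=\varepsilon(d\phi)=0 .$$
Hence $\varepsilon$ kills $\Omega^1(U)^\Gamma\otimes A$ as well. ∎

**Remark 4.5.** The semistable stack of class $n\delta$ parametrizes length $n$ sheaves on the crepant resolution $S\times\mathbb C^2$. By Proposition 3.4, its Hall algebra $\bigoplus_n\mathsf H^{ss}_{n\delta}$ is the subalgebra $\mathrm U\big(\mathfrak e_+^\Gamma\ltimes(z\mathfrak h[z]\otimes A)\big)$ of $\mathsf H$. The points of the resolution see only the Cartan currents, and the real roots enlarge these to $\widehat{\mathfrak n}\otimes A$.
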